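\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{subsection}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\BC}{\mathbb C}\nc{\BG}{\mathbb G}\nc{\BO}{\mathbb O}\nc{\BQ}{\mathbb Q}
\nc{\CA}{\mathcal A}\nc{\CB}{\mathcal B}\nc{\CC}{\mathcal C}\nc{\CF}{\mathcal F}
\nc{\CK}{\mathcal K}\nc{\CL}{\mathcal L}\nc{\CO}{\mathcal O}\nc{\CS}{\mathcal S}
\nc{\CW}{\mathcal W}\nc{\CX}{\mathcal X}\nc{\bM}{\mathbf M}
\nc{\fg}{\mathfrak g}\nc{\ft}{\mathfrak t}\nc{\fb}{\mathfrak b}\nc{\fz}{\mathfrak z}
\nc{\fE}{\mathfrak E}\nc{\fF}{\mathfrak F}\nc{\fS}{\mathfrak S}\nc{\osp}{\mathfrak{osp}}
\nc{\SO}{\on{SO}}\nc{\Sp}{\on{Sp}}\nc{\GL}{\on{GL}}\nc{\Gr}{\on{Gr}}\nc{\IC}{\on{IC}}
\nc{\Sph}{\on{Sph}}\nc{\Ext}{\on{Ext}}\nc{\Hom}{\on{Hom}}\nc{\RHom}{\on{RHom}}
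\nc{\End}{\on{End}}\nc{\Rep}{\on{Rep}}\nc{\Sym}{\on{Sym}}\nc{\Ad}{\on{Ad}}
\nc{\pr}{\on{pr}}\nc{\eu}{\on{eu}}\nc{\perf}{\mathrm{perf}}
\nc{\modu}{\text{-}\mathrm{mod}}\nc{\iso}{\xrightarrow{\ \sim\ }}

\begin{document}

\title{Relative Langlands duality for $\osp(N|2n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the $S$-dual of $\SO(N)\times\Sp(2n)\circlearrowright\BC^N\otimes\BC^{2n}$ for all $N,n\geq1$. For $N\ne2n+1$ it is an equivariant Slodowy slice of hook type. The category of spherical modules over the Weyl algebra is the category of equivariant perfect complexes on the dual variety, as a module over both Hecke categories. With loop rotation, the dual variety is replaced by its quantization. The equivalence was known for $N=2n+1$ and $N=2n$, without loop rotation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Weyl modules and relative Langlands duality}
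Put $\CO=\BC[\![t]\!]$ and $\CK=\BC(\!(t)\!)$. Let $\bM$ be a symplectic representation of a connected reductive group $G$, and let $\CW$ be the Weyl algebra of $\bM_\CK$. The loop group $G_\CK$ acts on $\CW\modu$, possibly with a metaplectic twist. Hence the derived Satake category acts on the $G_\CO$-equivariant modules. The internal endomorphisms of the vacuum module form the ring object of \cite{bdfrt}, and its image under the derived Satake equivalence defines the $S$-dual variety $\bM^\vee$.

For hyperspherical $\bM$, the non-polarized form of \cite[Conjecture 7.5.1]{bzsv} predicts that the whole spherical category consists of $G^\vee$-equivariant perfect complexes on $\bM^\vee$. Loop rotation is expected to quantize $\bM^\vee$. We prove both predictions for $G=\SO(N)\times\Sp(2n)$ and $\bM=\BC^N\otimes\BC^{2n}$, the setting of the theta correspondence.

\subsection{Earlier work}
Braverman, Finkelberg, Kazhdan and Travkin \cite{bfkt} proved the equivalence for $N=2n+1$, as a converse to \cite{bft}. Mezer \cite{me} proved it for $N=2n$. He announces that his approach extends to all even $N$, and lists odd $N$ as future work. Fu \cite{fu} treated the pairs $\GL(n)\times\GL(m)$, $n<m$, and stated the case of even $N$ as his Conjecture~1. For $N=1$ the ring object was computed in \cite{bdfrt}. For even $N$, Lysenko \cite{ly} compared the two actions of perverse Hecke functors on the vacuum. The expected dual varieties are listed in \cite[Table 1]{fiu}.

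\subsection{The subject of this paper}
Write $\CS_\lambda$ for the Slodowy slice to a nilpotent of Jordan type $\lambda$. We show that $\bM^\vee$ is as follows.
\[
\begin{array}{l|l}
N=2m,\ m\leq n&\SO(2n+1)\times\CS_{(2n+1-2m,\,1^{2m})}\\
N=2m,\ m>n&\SO(2m)\times\CS_{(2m-2n-1,\,1^{2n+1})}\\
N=2m+1,\ m<n&\Sp(2n)\times\CS_{(2n-2m,\,1^{2m})}\\
N=2m+1,\ m>n&\Sp(2m)\times\CS_{(2m-2n,\,1^{2n})}\\
N=2n+1&T^*\Sp(2n)\times\BC^{2n}
\end{array}
\]
Theorem~\ref{main} gives the equivalence of categories in all these cases, compatibly with both Hecke actions. It also gives the loop rotation equivariant version, which is not contained in \cite{bfkt,me} even in equal ranks. The main theorems of those papers are not used. We do not address factorization structures, or the global conjecture of \cite{bfkt}.

\subsection{The method}
As in \cite{bfkt}, we prove that the vacuum generates, compute its deequivariantized Ext-algebra $\fE$, and prove formality. The orbit classification in the first step is a geometric form of Howe's lattice model argument \cite[Chapter 5]{mvw}. Special cases appear in \cite[\S3]{fu} and \cite[\S5]{me}.

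The second step uses no pseudo-slice. We filter $\fE$ by supports and localize to a torus, as is done for Coulomb branches in \cite{bfn}. The lowest classes are two vectors and a linear map between the standard representations of the two dual groups. They satisfy a Sylvester equation, and this equation produces the slice.

For formality we use weights, following \cite{bf}. To obtain a Galois action on the ring object, we show that the universal ring object of \cite{bdfrt} is rigid.

\section{Setup}

\subsection{Weyl algebra}
Fix $N,n\geq1$ and put $m=\lfloor N/2\rfloor$. Let $V_o=\BC^N$ be orthogonal and $V_s=\BC^{2n}$ symplectic, with standard hyperbolic bases. Set
\[G_o=\SO(V_o),\quad G_s=\Sp(V_s),\quad G=G_o\times G_s,\quad\bM=V_o\otimes V_s.\]
The space $\bM_\CK$ carries the residue form $\langle\,,\rangle$. We use the category $\CW\modu$ of \cite[\S2.1]{bfkt}. It is the colimit, under direct images, of the categories of $D$-modules on the finite-dimensional subspaces of $\CX=\bM_\CK/\bM_\CO$. The vacuum $E_0$ is the delta module at the origin.

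By \cite[Lemma 2.4.1]{bdfrt}, the group $\Sp(\bM)_\CK$ acts strongly on $\CW\modu$ at level $-1/2$. On $G_{o,\CK}$ this level is integral. On $G_{s,\CK}$ it is integral for even $N$ and half-integral for odd $N$. We untwist the integral part. Let
\[\CC=\CW\modu^{G_\CO,\mathrm{lc}}\]
be the dg-category of equivariant objects that are compact after forgetting equivariance. Let $\Sph$ be the monoidal dg-category of locally compact $G_\CO$-equivariant $D$-modules on $\Gr_G$, twisted along $\Gr_{G_s}$ when $N$ is odd. It acts on $\CC$.

Loop rotation acts on $\bM_\CK$ by $f(t)\mapsto cf(c^2t)$, $c\in\BG_m$. It preserves the form, and its normally ordered quadratic Hamiltonian extends the above action to $\Sp(\bM)_\CK\rtimes\BG_m$. Replacing $G_\CO$ by $G_\CO\rtimes\BG_m$ defines $\CC_\hbar$ and $\Sph_\hbar$. Here $\hbar\in H^2_{\BG_m}(\mathrm{pt})$ is the weight of $t$, up to a sign fixed in \S\ref{loop}.

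\subsection{The Satake category}\label{satake}
The dual group is $G^\vee=G_o^\vee\times G_s^\vee$. It equals $\SO(2m)\times\SO(2n+1)$ for even $N$ and $\Sp(2m)\times\Sp(2n)$ for odd $N$. Let $U_i$ be the standard representation of $G_i^\vee$, with its form $(\,,)$. Throughout, $\{i,j\}=\{o,s\}$. We also label the factors by $1,2$ so that
\[r:=\dim U_2-\dim U_1\geq0.\]
Then $G_1$ has rank $\min(m,n)$. We identify $\fg_i^\vee$ with its dual by $\frac12\on{tr}_{U_i}$.

Let $T\subset G$ be the diagonal torus, $W$ the Weyl group, and $R=H^\bullet_G(\mathrm{pt})=\BC[\ft]^W$. Let $\Pi_i$ be the set of nonzero weights of $U_i$. These are the coweights $\pm\varepsilon_k$ of $G_i$, and we also view them as the coordinate functions $\pm\varepsilon_k$ on $\ft$. The weights of $\bM$ are the sums $\nu+\nu'$ with $\nu\in\Pi_o$, $\nu'\in\Pi_s$, together with $\Pi_s$ if $N$ is odd. Put
\[\chi_i(z)=\prod_\nu(z-\nu)\in R[z],\]
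the product over all weights of $U_i$, including zero if it occurs.

For dominant $\lambda$, let $L_\lambda$ be the irreducible representation of $G^\vee$. Let $\IC_\lambda$ and $\nabla_\lambda$ be the intermediate and $*$-extensions of the perverse rank one local system on $\Gr^\lambda$. Put $\fS=\Sym(\fg^\vee[-2])$, so that $\fS^{G^\vee}=R$. Let $x_i\in(\End U_i\otimes\fS)^{G^\vee}$ be the tautological element. We use three facts.

\smallskip\noindent
(S1) There is a monoidal equivalence $D^{G^\vee}_\perf(\fS)\cong\Sph$, written $U\otimes\fS\mapsto\IC(U)$, with $\IC(L_\lambda)=\IC_\lambda$. See \cite{mv,bf} in the untwisted case and \cite{fl,dlyz} in the twisted case.

\smallskip\noindent
(S2) The $R$-module $\Ext^\bullet(\IC_\lambda,\nabla_\mu)$ is free and lives in even degrees. It vanishes unless $\mu\leq\lambda$ in the dominance order of $G^\vee$. The natural map from $\Ext^\bullet(\IC_\lambda,\IC_\mu)$ to it is onto.

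In the untwisted case this follows from parity vanishing \cite{lu}. In the twisted case (S1) identifies the category for $G_s$ with the untwisted category for $\SO(2n+1)$. The identification preserves $\nabla_\mu$, because $\nabla_\mu$ is the projection of $\IC_\mu$ to the right orthogonal of the $\IC_\kappa$, $\kappa<\mu$. So (S2) carries over.

\smallskip\noindent
(S3) The element $x_i\in\Ext^2(\IC(U_i),\IC(U_i))$ is the multiple of the Chern class of the determinant bundle whose restriction to $t^\nu$ is $\nu$, for $\nu\in\Pi_i$.

This is a normalization of (S1), cf.\ \cite[Appendix B]{me}. It is clear for $\SO(2)$. Otherwise $\Ext^2_{\Sph_{G_i}}(\IC(U_i),\IC(U_i))$ is spanned by the tautological elements of the simple factors of $\fg_i^\vee$, and we rescale these factors. It follows that $x_i$ has characteristic polynomial $\chi_i$.

\smallskip
For odd $N$ there is one more choice. The monoidal structure of the functor $\IC$ on $\Rep(G^\vee)$ may be multiplied by the sign $(-1)^{p_s(U)p_o(U')}$, where $p_i$ is the parity under $-1\in G_i^\vee$. This is the choice of a sign rule for commuting the two Hecke actions, and it affects neither action separately. We fix it in Lemma~\ref{comm}.

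\subsection{The dual variety}\label{dual}
Suppose $r>0$. Write $U_2=U_1\oplus U_0$ orthogonally, and take a principal triple $(e,h,f)$ in the Lie algebra of isometries of $U_0$. Let $\CS=e+\fz_{\fg_2^\vee}(f)$ and
\[\bM^\vee=G_2^\vee\times\CS.\]
This is the Whittaker reduction of $T^*G_2^\vee$ with respect to $e$. The group $G^\vee$ acts by $(g_1,g_2)(g,s)=(g_2gg_1^{-1},\Ad_{g_1}s)$. The moment map is $(-s_1,\Ad_gs)$, where $s_1$ is the $U_1$-block of $s$. The grading comes from $c\cdot(g,s)=(gc^h,c^2\Ad_{c^{-h}}s)$.

If $r=0$, put $h=0$, $\CS=\fg_1^\vee\oplus U_1$ and $\bM^\vee=G_2^\vee\times\CS=T^*G_2^\vee\times U_1$. The moment map sends $(g,y,v)$ to $\big(-y,\Ad_g(y+v(v,\cdot))\big)$.

In both cases, as a graded $G_1^\vee$-variety,
\begin{equation}\label{slice}
\CS\cong\fg_1^\vee\oplus U_1\oplus\BC^{\lfloor r/2\rfloor},
\end{equation}
with coordinates of degrees $2$, $r+1$ and $4,8,\dots,4\lfloor r/2\rfloor$ respectively. We regard $\BC[\bM^\vee]$ as an associative dg-algebra with zero differential. Its elements of odd degree commute.

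Let $\BC_\hbar[\bM^\vee]$ be the standard graded quantization, with $\deg\hbar=2$. For $r>0$ it is the equivariant $W$-algebra of \cite{lo}; its $G_2^\vee$-invariants form the Rees algebra of the finite $W$-algebra of $(\fg_2^\vee,e)$. For $r=0$ it is the Rees algebra of $D(G_2^\vee)\otimes\mathrm{Weyl}(U_1)$. It is flat over $\BC[\hbar]$, and it has a $G^\vee$-action with a quantum moment map from $U_\hbar(\fg^\vee)$. If $N=2$, the quantum moment map of $\SO(2)$ can be shifted by a multiple of $\hbar$, and the theorem below holds for a suitable shift.

\subsection{Main theorem}

\begin{thm}\label{main}
For all $N,n\geq1$ there are equivalences of dg-categories
\[D^{G^\vee}_\perf(\BC[\bM^\vee])\iso\CC,\qquad D^{G^\vee}_\perf(\BC_\hbar[\bM^\vee])\iso\CC_\hbar,\]
taking the free module of rank one to $E_0$. They are equivalences of module categories over
\[D^{G^\vee}_\perf(\fS)\cong\Sph\quad\text{and}\quad D^{G^\vee}_\perf(U_\hbar(\fg^\vee))\cong\Sph_\hbar\]
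respectively, which act on the left-hand sides through the (quantum) moment map.
\end{thm}

The last category consists of Harish-Chandra bimodules. At the dg-level, the Satake equivalences are those obtained from weights as in \cite{bf}; see \S\ref{formality}. Descent along the free action of $G_2^\vee$ gives the following.

\begin{cor}
We have $\CC\cong D^{G_1^\vee}_\perf(\BC[\CS])$. If $U\in\Rep(G_2^\vee)$ and $U^{(k)}\in\Rep(G_1^\vee)$ is the $k$-eigenspace of $h$ on $U$, then
\[\IC(U)*E_0\cong\bigoplus_k\IC(U^{(k)})*E_0[k].\]
\end{cor}

For even $N$, the last formula is the $D$-module form of the comparison in \cite{ly}. We now turn to the proof of the theorem.

\section{The proof}

\subsection{The Hecke action generates $\CC$}
Let $\widetilde\CX$ be the quotient of the Heisenberg group of $\bM_\CK$ by $\bM_\CO$. It is a $\BG_a$-torsor over $\CX$, and $\CW\modu$ is the category of $(\BG_a,\exp)$-equivariant $D$-modules on it. This description respects the strong action of $G_\CO$. Indeed, the two actions come from the same action on $\CW$, and both make $E_0$ equivariant.

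The stabilizer of $y\in\CX$ acts on the fibre of $\widetilde\CX$ over $y$ through an additive character with differential $\zeta\mapsto\frac12\langle\zeta y,y\rangle$. Call $y$ \emph{relevant} if this character is trivial. Equivariant objects have zero fibres at all other points.

Let $\lambda$ be a dominant coweight of $G_1$. Let $\ell_1\geq\dots\geq\ell_l>0$ be the absolute values of its nonzero coordinates, and put $|\lambda|=\sum\ell_k$. Let $u_1,\dots,u_l$ be the basis vectors of $V_1$ with $t^\lambda u_k=t^{-\ell_k}u_k$. Let $u'_1,\dots,u'_l$ be the first $l$ basis vectors of $V_2$; they span an isotropic subspace. Define
\[y_\lambda=\sum_kt^{-\ell_k}u_k\otimes u'_k,\qquad\BO_\lambda=G_\CO\cdot y_\lambda\subset\CX.\]
View $y\in\CX$ as a map $V_{2,\CO}\to V_{1,\CK}/V_{1,\CO}$, and write its image as $P(y)/V_{1,\CO}$. Then $P(y_\lambda)=t^\lambda V_{1,\CO}+V_{1,\CO}$.

The $G_{1,\CO}$-orbit of this lattice determines $\lambda$. The $\ell_k$ are its elementary divisors. When $G_1=\SO(2m)$ and $l=m$, the sign of $\lambda_m$ is read from the family of the maximal isotropic subspace $(P\cap t^{-1}V_{1,\CO})/V_{1,\CO}$.

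\begin{lem}\label{orbits}
The relevant orbits are the $\BO_\lambda$. Their stabilizers are connected.
\end{lem}

\begin{proof}
Write a relevant point in Smith form $y=\sum_{k\leq l}t^{-\ell_k}u_k\otimes u'_k$. Here $\ell_1\geq\dots\geq\ell_l>0$, and for now $(u_k)$ and $(u'_k)$ are arbitrary parts of bases of $V_{1,\CO}$ and $V_{2,\CO}$. Choose $u_k^*\in V_{1,\CO}$ with $(u_k^*,u_{k'})=\delta_{kk'}$.

Let $k\leq k'$ and $c\geq\ell_k$. The element
\[\zeta=t^c\big(u_k^*(u_{k'}^*,\cdot)\mp u_{k'}^*(u_k^*,\cdot)\big)\in\fg_{1,\CO}\]
stabilizes $y$, and $\langle\zeta y,y\rangle=\pm2\on{Res}\,t^{c-\ell_k-\ell_{k'}}(u'_k,u'_{k'})\,dt$. Hence $(u'_k,u'_{k'})\in t^{\ell_{k'}}\CO$. Symmetrically, $(u_k,u_{k'})\in t^{\ell_{k'}}\CO$.

We may change $u_{k'}$ by an element of $t^{\ell_{k'}}V_{1,\CO}$ without changing $y$ or these congruences. Do this for $k'=1,2,\dots$ in turn. Adding multiples of the dual vectors makes $u_{k'}$ orthogonal to its predecessors and, by Hensel's lemma, isotropic. Treat the $u'_k$ in the same way. Both frames are now isotropic. By Witt's theorem over $\CO$, the group $G_{i,\CO}$ is transitive on isotropic $l$-frames, except that there are two orbits for $\SO(2m)$ and $l=m$. In that case $m\leq n$, so $G_1=\SO(2m)$, and the two orbits give the two signs of $\lambda_m$. Thus $y$ lies in some $\BO_\lambda$.

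Conversely, for $y=y_\lambda$ and $\zeta=(\zeta_1,\zeta_2)$, each term of $\langle\zeta y,y\rangle$ contains a factor $(u_k,u_{k'})$ or $(u'_k,u'_{k'})$, and so vanishes.

The stabilizer of $y_\lambda$ maps to the connected group $\on{Aut}_\CO(P(y_\lambda)/V_{1,\CO})$. This map is onto. Indeed, an automorphism lifts to $g\in\GL(l,\CO)$ with $t^\ell gt^{-\ell}\in\GL(l,\CO)$. Let $g$ act on the $u_k$, and let the inverse transpose of $t^\ell gt^{-\ell}$ act on the $u'_k$. The kernel consists of the elements fixing each $u_k$ and $u'_k$ modulo $t^{\ell_k}$. Loop rotation contracts it to the pointwise stabilizer of the two frames in $G$, which is connected.
\end{proof}

For a coweight $\lambda$ of $G$, put $E_\lambda=t^\lambda E_0$. It is the constant $D$-module on the subspace $\CX_\lambda=(t^\lambda\bM_\CO+\bM_\CO)/\bM_\CO$.

\begin{prop}\label{gen}
The objects $\IC(U)*E_0$, $U\in\Rep(G_1^\vee)$, generate $\CC$ as a triangulated category. The same holds for $\CC_\hbar$.
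\end{prop}

\begin{proof}
By Lemma~\ref{orbits}, the orbit $\BO_\lambda$ carries a unique irreducible equivariant object $\CL_\lambda$, of rank one. Let $j_\lambda$ be the embedding of this orbit.

Take $\CF\ne0$ in the heart of $\CC$. By Kashiwara's lemma and generic freeness, $\CF$ has nonzero fibres at the general points of its support, so these points are relevant. A finite-dimensional subspace of $\CX$ meets only finitely many $\BO_\lambda$. Hence some $\BO_\lambda$ is open in the support, and the cone of $\CF\to j_{\lambda*}j_\lambda^*\CF$ has smaller support. By induction, every object of $\CC$ is holonomic and is a finite extension of the objects $j_{\lambda*}j_\lambda^!\CF$. In particular the $j_{\lambda*}\CL_\lambda$ generate $\CC$.

Up to shift, $\nabla_\lambda*E_0$ is the $*$-average of $E_\lambda$ over $G_\CO$. So it is the direct image of a rank one local system from the total space of the family $g\CX_\lambda$ over $\Gr^\lambda_{G_1}$. The fibre of this family over $y\in\CX$ is the set of self-dual lattices $\Lambda\in\Gr^\lambda_{G_1}$ with $P(y)\subset\Lambda+V_{1,\CO}$. Comparing lengths, the fibre over $y_\mu$ is empty unless $|\mu|<|\lambda|$ or $\mu=\lambda$.

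Let $\mu=\lambda$, put $P=P(y_\lambda)$, and let $P^\vee$ be the dual lattice. The fibre consists of the isotropic $\CO$-stable complements to $V_{1,\CO}/P^\vee$ in $P/P^\vee$. These are the graphs of the maps $t^\lambda V_{1,\CO}/P^\vee\to V_{1,\CO}/P^\vee$ that satisfy a linear symmetry condition. So the fibre is a vector space.

Consider the subgroup $\BG_m\subset T$ with weight $1$ on the $u_k$, weight $-1$ on the $u'_k$, and opposite weights on the dual vectors. It fixes $y_\lambda$ as an element of $\bM_\CK$, and it dilates this vector space. An equivariant rank one local system on the fibre is therefore trivial. Hence $j_\lambda^!(\nabla_\lambda*E_0)$ is a shift of $\CL_\lambda$. Induction on $|\lambda|$ shows that the $\nabla_\lambda*E_0$ generate $\CC$.

Loop rotation, corrected by a cocharacter of $T$, fixes $y_\lambda$. So the stabilizers stay connected, and the same proof applies to $\CC_\hbar$.
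\end{proof}

\subsection{A deequivariantized Ext-algebra}
Let $\CA\in\on{Ind}\Sph$ be the internal endomorphism algebra of $E_0$, so that $\RHom(\CF,\CA)=\RHom(\CF*E_0,E_0)$. Define the graded $G^\vee$-algebra $\fE$ by
\[\fE(U):=\Hom_{G^\vee}(U,\fE)=\Ext^\bullet(\IC(U)*E_0,E_0).\]
By (S1) it is an $\fS$-algebra in which $\fS$ is central. Also $\fE^{G^\vee}=R$. We write $\doteq$ for equality up to a factor in $\BC^\times$.

Put $d(\lambda)=\frac12\sum_\beta|\langle\beta,\lambda\rangle|$, the sum over the weights $\beta$ of $\bM$. Each $E_\lambda$ is a $T$-equivariant tensor product of $D$-modules on lines, each factor being $\delta_0$ or $\CO_{\mathbb A^1}$. On a line of weight $\beta$, the equivariant Ext between these two modules, in either direction, is generated in degree $1$. The two generators compose to $\pm\beta$. Therefore $\Ext_T^\bullet(E_\lambda,E_\mu)$ is freely generated over $\BC[\ft]$ by one class of degree $d(\lambda-\mu)$. For $\nu\in\Pi_i$ and $\nu'\in\Pi_j$, the generators compose as follows:
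\begin{align}
(E_0\to E_\nu\to E_0)&\doteq\textstyle\prod_{\langle\beta,\nu\rangle=1}\beta,\label{ab1}\\
(E_{\nu+\nu'}\to E_\nu\to E_0)&\doteq(\nu-\nu')\cdot(E_{\nu+\nu'}\to E_0).\label{ab2}
\end{align}

The $!$-fibre of $\CA$ at $t^\lambda$ is $\RHom_\CW(E_\lambda,E_0)=\BC[-d(\lambda)]$, cf.\ \cite{bdfrt}. Hence the filtration of $\CA$ by supports has graded pieces $\nabla_\lambda[-a(\lambda)]$, where
\[a(\lambda)=d(\lambda)-\dim\Gr^\lambda\equiv N\textstyle\sum_k\lambda_k\pmod2.\]
In particular the parity of $a$ is constant on cosets of the root lattice of $G^\vee$. For a dominant coweight $\lambda$ of $G_i$, direct computation gives
\begin{equation}\label{deg}
a(\lambda)=\sum_k(a_i+2k-2)|\lambda_k|,\qquad a_i:=1+\dim U_j-\dim U_i.
\end{equation}
For the highest weight of $U_o\otimes U_s$ we get $a=a_o+a_s-2=0$.

Restriction to $\Gr^\lambda$ gives the \emph{leading term} map
\[\fE(L_\lambda)\to H_G^{\bullet-a(\lambda)}(\Gr^\lambda).\]
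A \emph{monopole} is an element of $\fE(L_\lambda)$ of degree $a(\lambda)$ with nonzero leading term.

Let $F=\BC(\ft)$, and let $\xi\in\ft^\vee(F)$ be the generic point. Evaluation at $\xi$ gives a map $\fS\to F$. Put $B=\fE\otimes_\fS F$. This algebra is graded by the weights of $T^\vee$, say $B=\bigoplus B_\mu$. Since $\fS\otimes_RF=F[G^\vee/T^\vee]$, we have
\begin{equation}\label{ind}
\fE\otimes_RF=(\BC[G^\vee]\otimes B)^{T^\vee},\qquad B_0=F.
\end{equation}

\begin{lem}\label{mono}
\textup{(1)} The $R$-module $\fE(L_\lambda)$ is free and lives in degrees of the parity of $a(\lambda)$. The leading term map is onto.

\textup{(2)} Choose a monopole $m_\mu$ for each $\mu$. Then $\fE(L_\lambda)$ is spanned by the classes $m_\mu\circ\phi$ with $\mu\leq\lambda$ and $\phi\in\Ext^\bullet(\IC_\lambda,\IC_\mu)$. The kernel of the leading term map is spanned by those with $\mu<\lambda$.

\textup{(3)} If an element of $\fE(L_\lambda)$ has zero leading term, then the composite $L_\lambda\to\fE\to B$ kills the extremal weight vectors.
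\end{lem}

\begin{proof}
The filtration by supports computes $\fE(L_\lambda)$ from the modules $\Ext^{\bullet-a(\mu)}(\IC_\lambda,\nabla_\mu)$, $\mu\leq\lambda$. By (S2) they are free and all have the same parity. So the connecting maps vanish, which gives (1).

The monopole $m_\mu$ factors through the part of $\CA$ supported on $\overline{\Gr}{}^\mu$, and it induces the canonical map $\IC_\mu\to\nabla_\mu$ up to a constant. By the surjectivity in (S2), the classes $m_\mu\circ\phi$ span the $\mu$-th graded piece. This gives (2).

In (3), the image of $L_\lambda$ lies in $\sum_{\mu<\lambda}\fS\cdot m_\mu(L_\mu)$. Its image in $B$ involves only weights of these $L_\mu$, and no extremal weight of $L_\lambda$ is among them.
\end{proof}

By (1), $\fE$ embeds into $\fE\otimes_RF$. So identities in $\fE$ can be checked in $B$.

\subsection{Two vectors and a Sylvester equation}
Choose a monopole $v_i\in\fE(U_i)$, of degree $a_i$. Using the form, we view it as an invariant vector in $U_i\otimes\fE$. For $\nu\in\Pi_i$, let $v_\nu\in B_\nu$ be its value on a weight vector of weight $\nu$. Let $\pr_\nu$ be the spectral projector of $x_i$ for the eigenvalue $\nu$; it is defined over $F$.

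Two small cases need a convention. If $N=1$, then $U_o=0$ and there is no $v_o$. If $N=2$, then $U_o$ is a sum of two characters. In that case $v_o$ is a sum of two monopoles, and arguments with leading terms are applied to each summand.

For even $N$, the module $(U_s\otimes\fS)^{G^\vee}$ is freely generated over $R$ by the Pfaffian vector $\pi$, which spans the generic kernel of $x_s$ \cite{ko1}. We normalize it so that
\[\varpi:=(\pi,\pi)=\chi_s'(0).\]
This $\varpi$ is one of the polynomial generators of $R$. For a rational function $\varphi(z)$, let $[\varphi]_-$ denote $\varphi$ minus its polynomial part.

\begin{lem}\label{pair}
Each $v_\nu$ is invertible, and $v_\nu v_{-\nu}=v_{-\nu}v_\nu\in F^\times$. One can choose $v_i$ so that
\[(v_i,(z-x_i)^{-1}v_i)=[\chi_j(z)/\chi_i(z)]_-.\]
For even $N$, the element $p:=(v_s,\pi)\in R$ then satisfies $p^2=\chi_o(0)$.
\end{lem}

\begin{proof}
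Write $v=v_i$, fix $\nu\in\Pi_i$, and restrict the equivariance to $T$. Near $t^\nu$, the sheaf $\IC(U_i)$ is a rank one local system on a smooth orbit. So there are Gysin and restriction maps
\[\delta_{t^\nu}\xrightarrow{\gamma}\IC(U_i)\xrightarrow{\rho}\delta_{t^\nu},\]
each of degree $\dim\Gr^\nu$. Their composite $\eu_\nu$ is the product of the tangent weights. By (S3), $\eu_\nu^{-1}\gamma\rho=\pr_\nu$.

Let $v^\dagger\in\Ext^{a_i}(E_0,\IC(U_i)*E_0)$ correspond to $v$ by duality. Since $v$ is a monopole, $v\gamma$ generates $\Ext_T^\bullet(E_\nu,E_0)$. Thus $v\pr_\nu\neq0$ for every $\nu\in\Pi_i$, and dually $\pr_\nu v^\dagger\ne0$. So $\rho v^\dagger$ is nonzero. It has degree $d(\nu)$, hence it generates $\Ext_T^\bullet(E_0,E_\nu)$. By \eqref{ab1},
\[(v,\pr_\nu v)\doteq\eu_\nu^{-1}\prod_{\langle\beta,\nu\rangle=1}\beta.\]
The product over $\beta$ is $\prod_{\nu'\in\Pi_j}(\nu-\nu')$, times $\nu$ if $i=s$ and $N$ is odd. Up to a constant, $\eu_\nu$ is $\prod_{\mu\in\Pi_i\smallsetminus\{\pm\nu\}}(\nu-\mu)$ times $1$, $\nu$ or $\nu^2$, for $G_i=\SO(2m)$, $\SO(2m+1)$ or $\Sp(2n)$ respectively. In all four cases we obtain
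\[(v,\pr_\nu v)\doteq\chi_j(\nu)/\chi_i'(\nu).\]

Applied to $\pm\nu$, this shows that $v_\nu v_{-\nu}$ and $v_{-\nu}v_\nu$ lie in $F^\times$. Hence $v_\nu$ is invertible and the two products agree. The constant in the last display is independent of $\nu$, by $W$-equivariance, or for $\SO(2)$ by the previous sentence. Rescale $v$ to make it $1$. This proves the formula unless $U_i$ has a zero weight.

In the remaining case $i=s$ and $N$ is even. The zero eigenvalue contributes $p^2/(\varpi z)$, so
\[(v,(z-x_s)^{-1}v)=[\chi_o/\chi_s]_-+\frac{p^2-\chi_o(0)}{\varpi z}.\]
The coefficient of $z^{-1}$ at infinity lies in $R$, so $p^2\equiv\chi_o(0)\pmod\varpi$. Now $\chi_o(0)=p_0^2$, where $p_0\in R$ is a multiple of the Pfaffian of $x_o$. Since $R/\varpi$ is a domain, $p=\pm p_0+b\varpi$ for some homogeneous $b\in R$. Replace $v$ by $v-b\pi$. It is still a monopole, the $v_\nu$ are unchanged, and now $p=\pm p_0$.
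\end{proof}

We also need to describe $\fE(U_o\otimes U_s)$. Let $Q\subset\Gr_{G_o}$ be the quadric supporting $\IC(U_o)$. For $b\in H_G^\bullet(Q)$, let $b(\nu)\in\BC[\ft]$ be its restriction to $t^\nu$. By Lemma~\ref{mono}(2), $\fE(U_o)=H^\bullet_G(Q)\,v_o$. By the same lemma, the kernel of the leading term map on $\fE(U_o\otimes U_s)$ is
\begin{equation}\label{ker}
0\ \text{ for odd }N,\qquad H_G^\bullet(Q)\,v_o\otimes\pi\ \text{ for even }N.
\end{equation}
The products $v_ov_s$ and $v_sv_o$ both lie in $\fE(U_o\otimes U_s)$. Their leading terms are determined by the restrictions to a fixed point $t^{\nu+\nu'}$, with $\nu\in\Pi_o$ and $\nu'\in\Pi_s$. By \eqref{ab2}, both restrictions are $\doteq\nu-\nu'$.

\begin{lem}\label{comm}
For even $N$, and for exactly one of the two sign rules when $N>1$ is odd, $\fE$ is commutative. It is also commutative for $N=1$. Moreover $\fE\otimes_RF\cong F[G^\vee]$.
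\end{lem}

\begin{proof}
The $v_\nu$ are invertible, $B_0=F$, and $\Pi_o\cup\Pi_s$ generates the weight lattice. So each $B_\mu$ is spanned over $F$ by a monomial in the $v_\nu$. By \eqref{ind}, it suffices to show that the $v_\nu$ commute.

Let $\nu,\mu\in\Pi_i$ with $\mu\ne\pm\nu$. Restrict $v_i\cdot v_i$ to the irreducible summand of $\Lambda^2U_i$ with extremal weight $\nu+\mu$. The result has degree $2a_i$, while by \eqref{deg} nonzero leading terms start in degree $2a_i+2$. Lemma~\ref{mono}(3) gives $[v_\nu,v_\mu]=0$.

Next, $v_ov_s-\epsilon v_sv_o$ has zero leading term for some $\epsilon\in\BC^\times$. So $v_\nu v_{\nu'}=\epsilon v_{\nu'}v_\nu$ for $\nu\in\Pi_o$ and $\nu'\in\Pi_s$. As $v_{\nu'}v_{-\nu'}$ is central, $\epsilon=\pm1$. For odd $N$, changing the sign rule replaces $\epsilon$ by $-\epsilon$, and we choose the rule with $\epsilon=1$.

For even $N$, \eqref{ker} gives $v_ov_s-\epsilon v_sv_o=bv_o\otimes\pi$. Pairing with $\pi$ yields $(1-\epsilon)p=\varpi\,b(\nu)$. Since $\varpi$ does not divide $p$, we get $\epsilon=1$.
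\end{proof}

Put $X=x_2$, $Y=-x_1$ and $w=v_2$. Let $\eta=1$ if the forms on the $U_i$ are symmetric and $\eta=-1$ otherwise. The characteristic polynomial of $Y$ is again $\chi_1$. Let $v$ be a scalar multiple of $v_1$ such that
\begin{equation}\label{res}
\begin{aligned}
(w,(z-X)^{-1}w)&=[\chi_1/\chi_2]_-,\\
(v,(z-Y)^{-1}v)&=\eta[\chi_2/\chi_1]_-.
\end{aligned}
\end{equation}

\begin{lem}\label{syl}
There is an invariant element $A\in\Hom(U_1,U_2)\otimes\fE$ of degree $0$ with
\[XA-AY=w\,(v,\cdot).\]
It is an isometric embedding. Moreover, for $u\in U_1$,
\[(w,X^kAu)=\delta_{k,r}(v,u)\quad(0\leq k\leq r),\qquad(w,X^kw)=\delta_{k,r-1}\quad(0\leq k<r).\]
\end{lem}

\begin{proof}
If $N=1$, only the last formula has content, and it follows from \eqref{res}. Let $N>1$, and let $A'\in\fE(U_o\otimes U_s)$ be a monopole. By (S3), the leading term of $(x_o-x_s)A'$ restricts to a nonzero constant times $\nu-\nu'$. So we can scale $A'$ to make $v_ov_s-(x_o-x_s)A'$ have zero leading term.

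For odd $N$ this difference vanishes by \eqref{ker}. For even $N$ it equals $bv_o\otimes\pi$. Pair with $\pi$, and write $(A',\pi)=b'v_o$. We get $p=\nu\,b'(\nu)+\varpi\,b(\nu)$. Since $\nu$ divides $p$ but not $\varpi$, it divides $b(\nu)$. Thus $b=x_ob''$ with $b''\in H_G^\bullet(Q)$, and the difference is $(x_o-x_s)(b''v_o\otimes\pi)$. We absorb $b''v_o\otimes\pi$ into $A'$.

In both cases $v_ov_s=(x_o-x_s)A'$. The form on $U_1$ turns $A'$ into a map $U_1\to U_2$, and turns $x_1$ into right multiplication by $-x_1$. After rescaling we obtain the Sylvester equation.

We check the other identities over $B$, where $X$ and $Y$ have simple and disjoint spectra. If $Yu=\alpha u$, then $Au=(v,u)(X-\alpha)^{-1}w$. By \eqref{res},
\[(w,X^kAu)=-(v,u)\,[z^k\chi_1/\chi_2]_-\big|_{z=\alpha}.\]
For $k\leq r$ the polynomial part of $z^k\chi_1/\chi_2$ is $\delta_{k,r}$, and $\chi_1(\alpha)=0$. This gives the first formula. The second follows by expanding \eqref{res} at infinity.

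Finally let $Yu'=\alpha'u'$, and put $\varphi=[\chi_1/\chi_2]_-$. Then
\[(Au',Au)=-(v,u')(v,u)\,\big(w,(-\alpha'-X)^{-1}(\alpha-X)^{-1}w\big).\]
By the resolvent identity, the right-hand side is $(v,u')(v,u)$ times the divided difference of $\varphi$ at $\alpha$ and $-\alpha'$. The function $\varphi$ takes the same value at all roots of $\chi_1$. So the result is $0$ if $\alpha'\ne-\alpha$, and it is $(v,u')(v,u)\chi_1'(\alpha)/\chi_2(\alpha)$ if $\alpha'=-\alpha$. In the latter case the residue of the second line of \eqref{res} at $\alpha$ reads
\[\eta\,\frac{(v,u')(v,u)}{(u',u)}=\eta\,\frac{\chi_2(\alpha)}{\chi_1'(\alpha)}.\]
Hence $(Au',Au)=(u',u)$ in all cases.
\end{proof}

\subsection{The slice}

\begin{prop}\label{iso}
There is an isomorphism $\BC[\bM^\vee]\iso\fE$ of graded $G^\vee$-algebras over $\fS$.
\end{prop}

\begin{proof}
We first construct a homomorphism, that is, an $\fE$-point of $\bM^\vee$. If $r=0$, then Lemma~\ref{syl} gives $w=Av$ and $A^{-1}XA=Y+v(v,\cdot)$. We take the point $(A,Y,v)$.

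Let $r>0$. By Lemma~\ref{syl}, the Gram matrix of $w,Xw,\dots,X^{r-1}w$ is anti-triangular with entries $\pm1$ on the anti-diagonal. These vectors are orthogonal to the image of $A$. So they form a basis of its orthogonal complement $U'\subset U_2\otimes\fE$.

Choose $w_0\in U_0$ with $fw_0=0$ and $(w_0,e^{r-1}w_0)=1$. By Gram--Schmidt, there are isometries $A_0\colon U_0\otimes\fE\to U'$ with
\[A_0e^kw_0\in X^kw+\on{span}(w,\dots,X^{k-1}w),\qquad0\leq k<r.\]
They form a torsor under the unipotent radical of the Borel subgroup of isometries of $U_0$ whose Lie algebra $\fb$ contains $f$. For each of them, the $U'$-block of $X$ pulls back to an element of $e+\fb$. By Kostant's theorem \cite{ko2}, there is exactly one $A_0$ for which this element lies in the Kostant slice.

Put $g=A\oplus A_0$ and $s=g^{-1}Xg$. The Sylvester equation shows that the $U_1$-block of $s$ is $Y$, and that its block $U_1\to U_0$ is $w_0(v,\cdot)$. The latter commutes with $f$, so $s\in\CS$. In the orthogonal case $\det g=\pm1$, because $\fE$ is a domain. There $r$ is odd, so replacing $(v,w)$ by $(-v,-w)$ if necessary gives $\det g=1$.

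By the uniqueness of $A_0$, the point $(g,s)$ is equivariant and homogeneous. Its moment map is $(-Y,X)=(x_1,x_2)$. In both cases we obtain a homomorphism $\psi\colon\BC[\bM^\vee]\to\fE$ of graded $G^\vee$-algebras over $\fS$, and its image contains the coordinates of $v$.

We show that $\psi$ is onto. The equivariant map $\on{Spec}\fE\to G_2^\vee$ gives $\fE=\BC[G_2^\vee]\otimes\fE^{G_2^\vee}$. By Lemma~\ref{mono}(2), it is therefore enough to find in the image of $\psi$ a monopole for each dominant coweight $\lambda$ of $G_1$.

Let $\epsilon_k\in U_1$ be a vector of weight $\varepsilon_k$, or of weight $-\varepsilon_k$ if $\lambda_k<0$. Put
\[f_k=\det\big((\epsilon_b,Y^{c-1}v)\big)_{1\leq b,c\leq k},\qquad f_\lambda=\prod_kf_k^{|\lambda_k|-|\lambda_{k+1}|}.\]
Then $f_\lambda$ is a highest weight vector of weight $\lambda$, and by \eqref{deg} it has degree $a(\lambda)$. Its image in $B$ is a product of Vandermonde determinants and of elements $v_\nu$, so it is nonzero. By Lemma~\ref{mono}(3), $f_\lambda$ generates a monopole. Hence $\psi$ is onto.

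Finally, $\bM^\vee$ is irreducible, and by \eqref{slice} its dimension is $\dim G^\vee+\on{rk}G$. By Lemma~\ref{comm}, this is also the transcendence degree of $\fE$. So $\psi$ is injective.
\end{proof}

\subsection{Loop rotation}\label{loop}
Let $\fS_\hbar$ and $\fE_\hbar$ be the deequivariantized Ext-algebras of the unit of $\Sph_\hbar$ and of $E_0\in\CC_\hbar$. Each isotypic component of $\fS$ and of $\fE$ lives in a single parity. So the spectral sequence for $\BG_m$-equivariance degenerates, and $\fS_\hbar,\fE_\hbar$ are flat graded deformations of $\fS,\fE$.

The next lemma is due to \cite{bf} in the untwisted case. We include an argument that also covers the twisted factor.

\begin{lem}\label{hc}
The objects $\IC(U)\in\Sph_\hbar$, with their Ext-groups, form the graded monoidal category of free Harish-Chandra bimodules $U\otimes U_\hbar(\fg^\vee)$. In particular $\fE_\hbar$ has a quantum moment map.
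\end{lem}

\begin{proof}
We treat one factor $G_i$; the case of $\SO(2)$ is immediate. The degree $2$ part of $\fS_\hbar$ is $\fg_i^\vee\oplus\BC\hbar$. An element $\zeta\in\fg_i^\vee$ can be convolved with $\IC(U)$ on the left or on the right. The results agree modulo $\hbar$, so they differ by $\hbar\theta_U(\zeta)$ with $\theta_U(\zeta)\in\End U$. This operator is natural in $U$ and satisfies the Leibniz rule. By Tannaka duality it comes from an equivariant map $\theta\colon\fg_i^\vee\to\fg_i^\vee$.

To find $\theta$, compare the left and right actions on $\IC(U_i)$ of the Casimir $\frac12\sum\varepsilon_k^2$. At $t^\nu$ they differ by $\frac12(\nu\pm\hbar)^2-\frac12\nu^2\equiv\pm\hbar\nu$ modulo $\hbar^2$. By (S3) this difference is $\pm\hbar x_i$. By the definition of $\theta$ it is also $\hbar\,\theta(x_i)$. So $\theta=\pm\mathrm{id}$, with the same sign for both factors. We choose the sign of $\hbar$ to make it $+$.

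Thus commutation with $\zeta$ is $\hbar$ times the action of $\zeta$. We get a map $U_\hbar(\fg^\vee)\to\fS_\hbar$, which is an isomorphism by flatness, and the bimodule structures are as stated.
\end{proof}

The following uniqueness argument is of a standard kind, cf.\ \cite{lo}.

\begin{prop}\label{quant}
The isomorphism of Proposition~\ref{iso} lifts to an isomorphism $\BC_\hbar[\bM^\vee]\iso\fE_\hbar$ of graded $G^\vee$-algebras with quantum moment maps.
\end{prop}

\begin{proof}
Identify both algebras with $\BC[\bM^\vee][\hbar]$ as graded $G^\vee$-modules. Suppose that the products and the moment maps agree modulo $\hbar^k$, where $k\geq1$. Let $\omega$ be the symplectic form of $\bM^\vee$; it has degree $2$.

At order $k$, the products differ by an invariant Hochschild cocycle. Its antisymmetrization is an invariant bivector of degree $-2k$. In both algebras, commutation with the moment map is $\hbar$ times the action of $\fg^\vee$. Hence the bivector kills the differentials of the components of the moment map.

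By means of $\omega$, the bivector becomes an invariant $2$-form of degree $4-2k\leq2$, killed by contraction with $\fg^\vee$. Such a form descends to $\CS$. By \eqref{slice}, there are no nonzero $2$-forms of this degree on $\CS$, except for constant forms on $U_1$ when $r=0$. Those are not killed by contraction with $\fg_1^\vee$. So the bivector vanishes. By the Hochschild--Kostant--Rosenberg theorem and reductivity, the cocycle is the coboundary of an invariant homogeneous cochain. We may therefore assume that the products agree modulo $\hbar^{k+1}$.

At order $k$, the moment maps differ by an equivariant map $\phi\colon\fg^\vee\to\BC[\bM^\vee]$ with values of degree $2-2k$. The $1$-form $\phi(dg\,g^{-1})$ on $G_2^\vee\times\CS$ is invariant. By means of $\omega$ it gives an invariant vector field $\vartheta$ of degree $-2k$. Applying $1\pm\hbar^k\vartheta$ preserves the products modulo $\hbar^{k+1}$ and removes the restriction of $\phi$ to $\fg_2^\vee$.

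What remains is an equivariant map $\fg_1^\vee\to\BC[\CS]$ with values of degree $2-2k\leq0$. It vanishes unless $k=1$ and $G_1^\vee=\SO(2)$. In that case it is the constant shift allowed in \S\ref{dual}.

This completes the inductive step. The process converges because each isotypic component of $\BC[\bM^\vee]$ is bounded below in degree.
\end{proof}

\subsection{Formality}\label{formality}
Everything in this subsection applies both with and without loop rotation.

Fix an isomorphism $\overline\BQ_\ell\cong\BC$. By the Riemann--Hilbert correspondence, $\Sph$ is the category of constructible $\ell$-adic sheaves on the Hecke stack, or on its gerbe of square roots of the determinant bundle. These stacks and their convolution diagrams are defined over $\BQ$. So an automorphism $\sigma$ of the ground field $\BC$ acts on $\Sph$ by a linear monoidal autoequivalence. Choose $\sigma$ acting on $H^2(B\BG_m)$ by a number $q$ of infinite order, and choose $q^{1/2}$.

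Call a complex with an automorphism $\tau$ \emph{pure} if $\tau-q^{k/2}$ is locally nilpotent on $H^k$ for every $k$. Pure complexes form a symmetric monoidal full subcategory of $D(\BC[\tau^{\pm1}])$. Its mapping spaces are discrete, because there are no Ext-groups between modules with different eigenvalues. Hence the cohomology functor identifies it, as a symmetric monoidal category, with a category of graded vector spaces with an automorphism. We conclude:

\smallskip\noindent
(P) A monoidal category enriched in pure complexes, together with a module category enriched in pure complexes, is equivalent to the pair obtained by taking cohomology.

\smallskip\noindent
This is the usual deduction of formality from purity; see \cite{bf,ch}.

On each factor, $\sigma$ preserves the $\IC_\lambda$ and commutes with fusion. By Tannaka duality there is an isomorphism of monoidal functors $\sigma\circ\IC\cong\IC$. With this choice $\sigma$ acts on $\fS$ by a $G^\vee$-equivariant automorphism, which is $q^k$ on $R^{2k}$. So it acts by $\pm q$ on each simple factor of $\fg^\vee[-2]$, and by $q$ on the centre. After replacing $\sigma$ by its square, it acts on $\fS^{2k}$ by $q^k$.

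Now (P), (S1) and Lemma~\ref{hc} give monoidal dg-equivalences $\Sph\cong D^{G^\vee}_\perf(\fS)$ and $\Sph_\hbar\cong D^{G^\vee}_\perf(U_\hbar(\fg^\vee))$. These are the equivalences meant in Theorem~\ref{main}. The same construction applies to the group $\Sp(\bM)$.

Let $\CA^u$ be the ring object for the pair $(\Sp(\bM),\bM)$. This is the case $N=1$ of our setting.

\begin{lem}\label{rigid}
There is an isomorphism of algebras $\sigma\CA^u\cong\CA^u$.
\end{lem}

\begin{proof}
First omit loop rotation. In this proof $G^\vee$ and $\fS$ refer to $\Sp(\bM)$. By Proposition~\ref{iso}, the cohomology of $\CA^u$ is $\fF=\BC[G^\vee\times\Sigma]$, where $\Sigma$ is the Kostant slice. The cohomology of $\CB:=\sigma\CA^u$ is the same algebra, with its $\fS$-structure rescaled by $q^{\deg/2}$. The grading automorphism of $\fF$ undoes this rescaling.

The morphism $\Sigma\to\fg^\vee/G^\vee$ is affine and flat. So $\CB^{*k}$ has cohomology $\fF^{\otimes_\fS k}$. By adjunction,
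\[\Ext^b_{\fS,G^\vee}(\fF^{\otimes k},\fF)=\Ext^b_{\BC[\Sigma]}(\BC[J]^{\otimes k},\BC[\Sigma]),\]
where $J\to\Sigma$ is the universal centralizer. By \cite{bfm}, $\BC[J]$ is the equivariant homology of the affine Grassmannian of the group dual to $G^\vee$. It is therefore free over $\BC[\Sigma]$, on generators of degrees $\leq0$. So these Ext-groups vanish for $b>0$, and for $b=0$ they live in degrees $\geq0$.

It follows that for all $k\geq0$ the complex $\RHom(\CB^{*k},\CA^u)$ has no negative cohomology, and that its $H^0$ is computed on cohomology algebras. The isomorphism of cohomology algebras thus gives an isomorphism of algebras in the homotopy category. The mapping spaces from all $\CB^{*k}$ to $\CA^u$ are discrete, so it lifts uniquely to an isomorphism of algebras in $\on{Ind}\Sph$.

With loop rotation, $\RHom(\CB^{*k},\CA^u)$ is replaced by its homotopy $\BG_m$-invariants. These have no negative cohomology and the same $H^0$. So the isomorphism lifts uniquely again.
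\end{proof}

Let $\iota$ be the map from the Hecke stack of $G$ to that of $\Sp(\bM)$. The functor $\iota^!$ is lax monoidal and commutes with $\sigma$. The counit $\iota_*\iota^!\to\mathrm{id}$ on affine Grassmannians turns the action of $\CA^u$ on $E_0$ into an action of $\iota^!\CA^u$. The resulting algebra map $\iota^!\CA^u\to\CA$ is an isomorphism, since both sides have $!$-fibre $\RHom_\CW(gE_0,E_0)$ at $g$. This description of $\CA$ is due to Drinfeld; see \cite{bdfrt}.

By Lemma~\ref{rigid} we obtain an isomorphism of algebras $\sigma\CA\cong\CA$. It induces a $G^\vee$-equivariant automorphism $\tau$ of $\fE$, and compatibly of $\fE_\hbar$.

\begin{lem}\label{pure}
After replacing $\sigma$ by its square, we can arrange that $\fE$ and $\fE_\hbar$ are pure.
\end{lem}

\begin{proof}
The automorphism $\tau_0=q^{-\deg/2}\tau$ of $\fE$ fixes $\fS$, so it acts on $B$. It sends $v_i$ to a monopole. By Lemma~\ref{mono}(3), it multiplies all $v_\nu$, $\nu\in\Pi_i$, by one constant. Since $v_\nu v_{-\nu}\in F^\times$ is fixed, this constant is $\pm1$.

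For the factor $\SO(2)$ there are instead two mutually inverse constants. We remove them by changing the isomorphism $\sigma\circ\IC\cong\IC$ by an element of the centre $\SO(2)\subset G^\vee$. Thus $\tau_0^2=1$ on $B$, hence on $\fE$. So $\fE$ is pure for $\sigma^2$. As $\sigma\hbar=q\hbar$, the $\hbar$-adic filtration shows that $\fE_\hbar$ is pure too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The objects of $\Sph$ are dualizable, and $E_0$ generates $\CC$ by Proposition~\ref{gen}. By the Barr--Beck theorem, $\on{Ind}\CC$ is the category of right $\CA$-modules in $\on{Ind}\Sph$. The isomorphism $\sigma\CA\cong\CA$ therefore extends the action of $\sigma$ from $\Sph$ to its module category $\CC$, fixing $E_0$.

Consider the full monoidal subcategory of $\Sph$ on the objects $\IC(U)$, and the full subcategory of $\CC$ on the objects $\IC(U)*E_0$, which is a module over it. By Lemma~\ref{pure}, both are enriched in pure complexes. By (P) and Proposition~\ref{iso}, this pair is equivalent to the pair formed by the free equivariant $\fS$-modules and the free equivariant $\BC[\bM^\vee]$-modules, with zero differentials. The former act on the latter through the moment map.

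The categories $\Sph$ and $\CC$ have bounded $t$-structures, so they are idempotent complete. They are generated by the two subcategories. Passing to perfect modules gives the first equivalence, together with its Hecke linearity. The second follows in the same way from Lemma~\ref{hc} and Proposition~\ref{quant}.
\end{proof}

\end{document}
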